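\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Reg}{\operatorname{Reg}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\step}[1]{\par\smallskip\emph{Step #1:}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{mthm}{Main Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{exmp}[thm]{Example}
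\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{On twisted minimal log discrepancies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach minimal log discrepancies $a_g$ to an automorphism $g$ of finite
order of a Kawamata log terminal pair, and prove that $a_g+a_{g^{-1}}$ is at
most the codimension at each generic point of the fixed locus. This halves the
upper bound given by lower semi-continuity. It follows that the formula of
Kawamata and Markushevich holds in every dimension: if a canonical singularity
of dimension $n$ and index $r$ has minimal log discrepancy strictly between
$n-2$ and $n$, the value is $n-2+\frac1r$. For isolated singularities we obtain
Shokurov's A.C.C. and index conjectures above $\frac{n-1}2$.
\end{abstract}
\maketitle

\setcounter{section}{-1}
\section{Introduction}

Let $(X,B)$ be a complex log variety, with minimal log discrepancy $a(\eta;B)$
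at a Grothendieck point $\eta$. Ambro \cite{Am} conjectured that this
invariant is lower semi-continuous on closed points. He showed that this
amounts to the inequality
\begin{equation}\label{ambro}
a(\eta;B)\le a(\xi;B)+\codim(\eta,\xi)\qquad(\eta\in\bar\xi),
\end{equation}
and proved it for $\codim\eta\le3$ and for toric pairs. When $\xi$ is the
generic point of $X$, it is Shokurov's bound $a(\eta;B)\le\codim\eta$.

The inequality was later proved for smooth varieties \cite{EMY}, local complete
intersections \cite{EM}, quotient singularities \cite{Nak} and hyperquotient
singularities \cite{NS1}. Li and Zhou \cite{LZ} obtained Shokurov's bound for
isolated Fano cones. Proofs of \eqref{ambro} in full generality have recently
been announced by Landi \cite{La} and by Liu \cite{Liu}; we know the second
preprint only from the account in \cite{GNS}.

Ambro's proof in dimension three rests on a finer fact: a singular terminal
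threefold point of index $r$ has minimal log discrepancy $1+\frac1r$
\cite{Kaw,Mrk}. Inequality \eqref{ambro} does not involve the index, although
the two invariants are expected to be closely tied:

\begin{conj}[Shokurov; see \cite{Sh,NS2}]\label{conj}
In a fixed dimension, the minimal log discrepancies of klt singularities
satisfy the ascending chain condition, and the index of such a singularity is
bounded in terms of its minimal log discrepancy.
\end{conj}

This is known, for instance, for terminal threefolds (see \cite{HLL} for a
version with boundary) and in the toric case \cite{Am2}. It is open in
general. The index conjecture fails without the klt assumption \cite{NS2}.

We sharpen \eqref{ambro} so that it does see the index. Let $g$ be an
automorphism of finite order of $(X,B)$, with fixed locus $X^g$. Call a
rational multiple $v$ of a divisorial valuation \emph{$g$-twisted} if
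$$
v(f)\equiv\theta\bmod\Z\quad\text{whenever}\quad
g^*f=e^{2\pi i\theta}f,\ f\in\C(X)^\times .
$$
Let $a_g(\eta;B)$ be the infimum of the log discrepancies of the $g$-twisted
valuations with center $\eta$. For log canonical pairs,
$a_{\id}(\eta;B)=a(\eta;B)$. If $X$ is smooth and $B=0$, then $a_g$ at a
generic point of $X^g$ is the age of $g$ (cf.\ \cite{IR}).

\begin{mthm}
Let $g$ be an automorphism of finite order of a log variety $(X,B)$, and let
$\eta\in X^g$.
\begin{enumerate}
\item If $(X,B)$ is log canonical at $\eta$, and $\xi\in X^g$ satisfies
$\eta\in\bar\xi$, then
$$a_g(\eta;B)\le a_g(\xi;B)+\codim(\eta,\xi).$$
\item If $(X,B)$ is klt at $\eta$, and $Z$ is an irreducible component of
$X^g$ containing $\eta$, then
$$a_g(\eta;B)+a_{g^{-1}}(\eta;B)\le 2\codim\eta-\codim Z .$$
\end{enumerate}
\end{mthm}

For $g=\id$, part (1) is \eqref{ambro} and part (2) is Shokurov's bound. Part
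(1) can be deduced from its case $g=\id$, applied to $(X\times\A^k)/\langle
g\rangle$ with $k$ large, so we claim no novelty for it. Our method proves it
along the way, and nothing below depends on \cite{La,Liu}.

The new statement is part (2). It is an equality for every $g$ if $X$ is smooth
and $B=0$. It has the following consequences.

\begin{cor}\label{half}
Let $(X,B)$ be klt. Let $Z$ be an irreducible component of the branch locus of
a finite cover of $X$ which is \'etale in codimension one, or of the
non-Cartier locus of a $\Q$-Cartier Weil divisor. Then
$$a(\eta;B)\le\codim\eta-\tfrac12\codim Z\qquad\text{for all }\eta\in Z .$$
\end{cor}

In the next two statements $X$ is normal of dimension $n\ge2$, $K_X$ is
$\Q$-Cartier of index $r$ at a closed point $x$, and $a(x)=a(x;0)$. Near $x$,
the points of index exactly $r$ form a closed set.

\begin{thm}\label{index}
Assume $X$ is klt, and let $c$ be the codimension of an irreducible component
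through $x$ of the set of points of index $r$. Then $a(x)$ is at most the least
fraction with reduced denominator $r$ which exceeds $n-\frac{c+1}2$.
\end{thm}

\begin{cor}\label{values}
\begin{enumerate}
\item Assume $K_X$ is Cartier in codimension two (e.g.\ $X$ is canonical). If
$n-2<a(x)\ne n$, then $a(x)=n-2+\frac1r$.
\item If $n-\frac32<a(x)\ne n$, then $r$ is odd and
$a(x)=n-\frac32+\frac1{2r}$.
\item Assume $X$ is klt, $K_X$ is Cartier away from $x$, and $r>1$. If
$a(x)>\frac{n-1}2$, then either $n$ is odd and $a(x)=\frac{n-1}2+\frac1r$, or
$n$ is even, $r$ is odd and $a(x)=\frac{n-1}2+\frac1{2r}$.
\end{enumerate}
In particular Conjecture~\ref{conj} holds, in every dimension, for canonical
singularities with $a(x)>n-2$, for all klt singularities with
$a(x)>n-\frac32$, and for isolated klt singularities with $a(x)>\frac{n-1}2$.
\end{cor}

The idea of the proof is the following. A small annulus in
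$X/\langle g\rangle$ with monodromy $g$ is a double cover of a disc. Hence it
defines a disc in the symmetric square, which meets the diagonal at two points,
each of log discrepancy $\frac n2$. We let these points collide without
allowing the disc to fall into the singular locus. The limit is a pair of arcs,
twisted by $g$ and $g^{-1}$, and a dimension count bounds their total log
discrepancy by $n$. The toric prototype is the pair of lattice points
$v,\bar v$ in \cite[Section 4]{Am}.

Section 1 collects facts on valuations. Section 2 enlarges small discs while
keeping them off the singular locus. It uses Poletsky's method \cite{Po}, in
the iterated form of \cite{BS}, and a maximum principle of Alexandrov type. We
learned from \cite{DGX} to vary a disc along a frame which is unitary on the
boundary. Section 3 contains the dimension count, which adapts Drinfeld's
finite-dimensional model \cite{Dr} and the jet computation of \cite{DL}. The
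Main Theorem is proved in Section 4, and its consequences in Section 5.

\section{Prerequisites}

Varieties are complex and quasi-projective. A \emph{log variety} $(X,B)$ is a
normal variety with an effective real divisor such that $K_X+B$ is
$\mathbb R$-Cartier. We write $a(E;B)$ for the \emph{log} discrepancy of a prime
divisor $E$ over $X$, and omit $B$ if it is zero. To say that $X$ is klt
includes that $K_X$ is $\Q$-Cartier.

By a \emph{valuation} we mean $v=\lambda\ord_E$ with $\lambda\in\Q_{\ge0}$. Its
log discrepancy is $a(v;B)=\lambda\,a(E;B)$, and it is \emph{integral} if
$\lambda\in\Z$. The trivial valuation is allowed. Valuations restrict to
valuations along dominant morphisms. Log discrepancies are preserved by
restriction along finite crepant morphisms \cite[proof of 5.20]{KM}.

\begin{notation}\label{contact}
Let $\mu\colon Y\to X$ be a log resolution of a log canonical pair $(X,B)$, and
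let $\sum E_i$ be a simple normal crossing divisor containing the exceptional
locus and the transform of $B$. Let $\alpha=(\alpha_i)\ne0$ be a vector of
non-negative integers, and $T$ a component of $\bigcap_{\alpha_i>0}E_i$. The
monomial valuation $v_{\alpha,T}$ with weights $\alpha$ along $T$ is integral,
its center on $X$ is $\mu(T)$, and
$$a(v_{\alpha,T};B)=\sum\alpha_i\,a(E_i;B).$$
Since $(Y,\sum E_i)$ is log canonical, this is the least log discrepancy of a
valuation $v$ centered in $T$ with $v(E_i)=\alpha_i$ for all $i$.

Let $\gamma\colon(\C,0)\to X$ be an arc not contained in $\mu(\bigcup E_i)$.
Its \emph{contact vector} $\alpha$ lists the orders of its lift along the $E_i$.
If $\alpha\ne0$, let $T$ be the component containing the origin of the lift,
and put $v_\gamma=v_{\alpha,T}$. Then $v_\gamma(f)=\ord(f\circ\gamma)$ whenever
the divisor of $f$ on $Y$ is supported on $\sum E_i$.
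\end{notation}

\begin{lem}\label{product}
Let $w$ be a valuation on the product of two log varieties $(X_i,B_i)$, with
restrictions $w_1,w_2$. Then $a(w;B_{X_1\times X_2})\ge a(w_1;B_1)+a(w_2;B_2)$.
Equality holds for the monomial valuation formed from $w_1$ and $w_2$.
\end{lem}

\begin{proof}
Choose smooth models $Y_i$ with $w_i=\lambda_i\ord_{E_i}$, omitting $E_i$ if
$w_i$ is trivial. At the center of $w$ on $Y_1\times Y_2$, the crepant boundary
is supported on $E_1\times Y_2+Y_1\times E_2$. This divisor has normal crossings
there, and $w$ takes the values $\lambda_1,\lambda_2$ on its components.
\end{proof}

Let $g$ be an automorphism of $(X,B)$ of order $o$. Let $\bar X=X/\langle
g\rangle$, with the effective boundary $\bar B$ that makes the quotient map
crepant. Choose $\varphi\in\C(X)^\times$ with $g^*\varphi=e^{2\pi i/o}\varphi$
and put $\psi=\varphi^o\in\C(\bar X)$. Every eigenfunction of $g$ is an
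invariant function times a power of $\varphi$. Hence restriction is a bijection
\begin{equation}\label{quot}
\{g^{\pm1}\text{-twisted valuations}\}\ \longrightarrow\
\{v\text{ integral on }\bar X:\ v(\psi)\equiv\pm1\bmod o\},
\end{equation}
which preserves log discrepancies. A twisted valuation is $g$-invariant, and it
is positive on regular eigenfunctions with eigenvalue different from $1$. So its
center lies in $X^g$. We identify $X^g$ with its image in $\bar X$, and put
$\inf\emptyset=+\infty$.

\begin{lem}\label{basic}
Let $(X,B)$ be log canonical and $\eta\in X^g$.
\begin{itemize}
\item[a)] If $g$ acts on $\A^2$ by the scalar $e^{2\pi i\theta}$, with
$\theta\in(0,1]\cap\Q$, then $a_g(\eta\times0;B\times\A^2)=a_g(\eta;B)+2\theta$.
\item[b)] Let $X_H$ be the preimage of the intersection of $\dim\eta$ general
hyperplane sections of $\bar X$, and $x\in X_H\cap\bar\eta$. If $\eta$ is not
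the generic point of $X$, then $a_{g^{\pm1}}(\eta;B)=a_{g^{\pm1}}(x;B|_{X_H})$.
\item[c)] If $(X,B)$ is klt, every closed point $x\in X^g$ is the center of a
$g$-twisted valuation.
\end{itemize}
\end{lem}

\begin{proof}
a) A twisted valuation centered at $\eta\times0$ restricts to a twisted
valuation centered at $\eta$, and takes values at least $\theta$ on both
coordinates of $\A^2$. Conversely, the monomial valuation formed from a twisted
valuation on $X$ and $\theta\ord_0$ is twisted. Apply Lemma~\ref{product}.

b) Take a log resolution of $(\bar X,\bar B)$ on which the divisor of $\psi$ and
the preimage of $\bar\eta$ are supported on $\sum E_i$, the latter being a union
of components. By \eqref{quot} and Notation~\ref{contact},
$a_{g^{\pm1}}(\eta;B)$ is the infimum of $\sum\alpha_ia(E_i;\bar B)$ over the
pairs $(\alpha,T)$ with $\mu(T)=\bar\eta$ and
$\sum\alpha_i\ord_{E_i}\psi\equiv\pm1\bmod o$. By Bertini's theorem, the same
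data compute the right hand side.

c) Let $\nu\colon Y\to X$ be a projective equivariant resolution such that
$F=\nu^{-1}(x)_{\rm red}$ is a simple normal crossing divisor. The map
$H^i(F,\C)\to H^i(F,\mathcal O_F)$ is surjective by Hodge theory, and it factors
through the stalk $(R^i\nu_*\mathcal O_Y^{\rm an})_x$ (cf.\ \cite{St}). This
stalk is zero for $i>0$, as klt singularities are rational \cite[5.22]{KM}.
Therefore the alternating trace of $g$ on $H^*(F,\mathcal O_F)$ is $1$. That
trace vanishes for an automorphism of finite order without fixed points
\cite{BFQ}, so $g$ fixes a point of $F$. Take local parameters there with
eigenvalues $e^{2\pi i\theta_j}$, $\theta_j\in(0,1]$. The monomial valuation with
weights $\theta_j$ is twisted.
\end{proof}

\section{Enlarging marked discs}

Let $\D$ be the open unit disc. Integrals over $\T=\partial\D$ are taken with
respect to normalized arc length.

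\begin{notation}\label{setup}
In this section and the next, $X\subset\C^N$ is an affine klt variety of
dimension $n\ge2$ containing the origin $x$, and $\omega$ is a generator of
$\mathcal O_X(rK_X)$. We fix positive integers $m,l$, and a prime divisor $E$ over
$X$ whose center contains $x$ and has codimension at least two. We make the
following choices.
\begin{itemize}
\item Linear coordinates $(u,y)\in\C^n\times\C^{N-n}$, and polynomials
$F=(F_1,\dots,F_{N-n})$ vanishing on $X$, such that
$\Delta=\det(\partial F/\partial y)$ is not identically zero on $X$. Near points
of $X$ with $\Delta\ne0$, the set $\{F=0\}$ equals $X$ and is \'etale over
$\C^n$.
\item A polynomial $h$, divisible by $\Delta$, not identically zero on $X$, and
vanishing on the center of $E$. We scale it so that $|h(p)|\le1$ for $|p|\le4$.
We may require $h$ to be divisible by any given non-zero regular function. Put
$H=X\cap\{h=0\}$.
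\item A log resolution $\mu\colon Y\to X$ of $(X,H)$ on which $E$ is a divisor.
We take it to be the blow-up of an ideal $I$ whose zero set $\Sigma\subset H$ has
codimension at least two. Let $\sigma$ be a vector of generators of $I$, and let
$E_i$ be the components of $\mu^{-1}(H)$.
\item Polynomial vector fields $V=(V_1,\dots,V_k)$ tangent to $X$, which span the
tangent space at each point of $X\setminus\Sigma$, and which lift to vector fields
on $Y$ vanishing along $\mu^{-1}(\Sigma)$. (Multiply generators of the tangent
sheaf by high powers of the generators of $I$.)
\end{itemize}
Let $\Phi(p,b)$ be the time one flow of $\sum b_jV_j$. Fix $\varepsilon>0$ such
that $\Phi$ is holomorphic near $\{|p|\le3,\ |b|\le3\varepsilon\}$ and
$|\Phi(p,b)-p|\le1$ there. The letter $C$ denotes positive constants which depend
only on these data.
\end{notation}

\begin{defn}
A \emph{marked disc} is a bounded holomorphic map $f\colon\D\to X$ such that
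$f^{-1}(\Sigma)$ consists of $l$ points $t_1,\dots,t_l$, at each of which the lift
$\tilde f\colon\D\to Y$ meets $E$ with order $m$ and meets no other $E_i$. It is
\emph{closed} if it extends holomorphically across $\T$, with
$f(\T)\cap\Sigma=\emptyset$. Its \emph{class} is the free homotopy class in
$\Reg(X)$ of its restriction to a circle enclosing the $t_j$. Two marked discs are
\emph{equivalent} if they have the same points $t_j$, the same values
$\tilde f(t_j)$, and the same class.
\end{defn}

If $f$ is marked, $|f|\le3$, and $b\colon\D\to\C^k$ is holomorphic with
$|b|\le3\varepsilon$, then $t\mapsto\Phi(f(t),b(t))$ is a marked disc equivalent to
$f$. Indeed, the lifted flows fix $\mu^{-1}(\Sigma)$ pointwise, and scaling $b$
gives a homotopy.

\begin{prop}\label{enlarge}
Every closed marked disc with $|f|\le\frac12$ and all $|t_j|\le\frac14$ is
equivalent to a marked disc $f'$ with $|f'|\le3$ and
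$\max_{|t|=1/2}|h(f'(t))|\ge1/C$.
\end{prop}

We first move the boundary of the disc away from $H$. This step does not use the
klt assumption.

\begin{lem}\label{boundary}
Every closed marked disc $f$ with $|f|\le\frac12$ is equivalent to a closed marked
disc $f_0$ with $|f_0|\le2$, such that $h\circ f_0$ has no zero on $\T$ and
$\int_\T\log|h\circ f_0|\ge-C$.
\end{lem}

\begin{proof}
Let $U=\{p\in X\setminus\Sigma:|p|<1\}$. For $p\in U$ the map $\Phi(p,\cdot)$ is a
submersion at $0$, so
$$\rho_0(p)=-\log\max_{|b|\le\varepsilon}|h(\Phi(p,b))|$$
is a continuous non-negative function on $U$. Call $b$ \emph{admissible} at $p$ if
$|b|<\varepsilon$ and $\Phi(p,\zeta b)\in U$ for all $|\zeta|\le1$. Define
$$\rho_{j+1}(p)=\inf_{b\text{ admissible}}\int_{\zeta\in\T}\rho_j(\Phi(p,\zeta b)).$$
These functions are upper semi-continuous and decrease to a function $\rho\ge0$.

\step1 \emph{$\rho\le C$ on $U\cap\{|p|\le\frac12\}$.} The function $\rho$ satisfies
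the sub-mean inequality on each disc $\zeta\mapsto\Phi(p,\zeta b)$ with $b$
admissible. The tangents of these discs at $p$ give all directions. So every $C^2$
function touching $\rho$ from above has non-negative Levi form at the point of
contact, which means that $\rho$ is plurisubharmonic. A plurisubharmonic function
on a normal space extends across an analytic subset of codimension at least two
\cite{GR}. Hence $\rho$ is locally bounded above near $\Sigma$ as well.

\step2 \emph{Let $f$ be a closed marked disc with $f(\T)\subset U$, and let
$\delta>0$. There is an equivalent closed marked disc $f'$ with $f'(\T)\subset U$
and $\int_\T\rho_j\circ f'<\int_\T\rho_{j+1}\circ f+4\delta$.}

Choose a continuous $\chi\ge\rho_{j+1}\circ f$ on $\T$ with
$\int\chi<\int\rho_{j+1}\circ f+\delta$. By semi-continuity and compactness, $\T$
splits into finitely many arcs, on each of which one vector $b$ is admissible at
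$f(t)$ and satisfies $\int_\zeta\rho_j(\Phi(f(t),\zeta b))<\chi(t)+\delta$. Scale $b$
down to $0$ very near the ends of the arcs. As $\rho_j\le\rho_0$ is bounded on the
compact set swept out, we get a continuous admissible $b(t)$ with
$$\int_t\int_\zeta\rho_j\bigl(\Phi(f(t),\zeta b(t))\bigr)<\int\chi+2\delta .$$
This strict inequality survives if we replace $\rho_j$ by a suitable continuous
majorant, and then $b$ by a uniformly close Laurent polynomial. For large $\kappa$,
$t^\kappa b(t)$ is a polynomial bounded by $\varepsilon$ on $\bar\D$. Put
$f'(t)=\Phi(f(t),t^\kappa b(t))$. As $\kappa\to\infty$, the integral of the majorant
over $f'(\T)$ tends to the double integral. This proves the claim.

\step3 By Step 1 and monotone convergence, $\int\rho_j\circ f\le C$ for some $j$.
Applying Step 2 $j$ times gives $f_1$ with $f_1(\T)\subset U$ and
$\int\rho_0\circ f_1\le C$. For $p\in U$, the function $\log|h(\Phi(p,b))|$ is
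plurisubharmonic and non-positive on $|b|\le3\varepsilon$. Use the sub-mean
inequality on the ball of radius $2\varepsilon$ about a point where it equals
$-\rho_0(p)$. This shows that its mean over $|b|\le\varepsilon$ is at least
$-4^k\rho_0(p)$. By Fubini's theorem, $f_0=\Phi(f_1,b)$ satisfies the integral bound
for a set of constant vectors $b$ of positive measure. Finally, the pairs
$(t,b)$, $t\in\T$, with $h(\Phi(f_1(t),b))=0$ form a real analytic set of dimension
at most $2k-1$. Its projection to $\C^k$ has measure zero.
\end{proof}

The klt assumption enters through the following potential. We write
$|\omega|^{2/r}$ for the volume form on $\Reg(X)$ defined by $\omega$.

\begin{lem}\label{potential}
There are $\tau>0$ and a bounded plurisubharmonic function $P$ on
$\{p\in X\setminus H:|p|<4\}$ with the following property. If $q$ is of class $C^2$
and $P-q$ has a local maximum at $p$, then
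$$(dd^cq)^n\ge|h|^{-2\tau}|\omega|^{2/r}\quad\text{at }p .$$
\end{lem}

\begin{proof}
Extend $\mu$ to a morphism from a projective manifold $\bar Y$ to $\mathbb P^N$, and
let $\theta$ be the pull-back of the Fubini--Study form. It is semipositive, with
$\int\theta^n>0$. Since $X$ is klt, for small $\tau$ the measure
$|h|^{-2\tau}|\omega|^{2/r}$, cut off to $|p|<4$, has density in $L^{1+\delta}(\bar Y)$
for some $\delta>0$. For such a measure, normalized to have mass $\int\theta^n$, there
is a bounded $\theta$-plurisubharmonic $\phi$ with $(\theta+dd^c\phi)^n$ equal to it
(\cite{EGZ1}, \cite[Theorem B]{BEGZ}). Add to $\phi$ the potential of $\theta$ on
$\C^N$, and multiply by a constant. We obtain a bounded plurisubharmonic $P$ with
$(dd^cP)^n=|h|^{-2\tau}|\omega|^{2/r}$. The density is continuous off $H$, so $P$ is a
subsolution in the viscosity sense \cite[Section 1]{EGZ2}. This is the stated
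property.
\end{proof}

\begin{proof} (of Proposition~\ref{enlarge})
Let $f_0$ be given by Lemma~\ref{boundary}.

\step1 \emph{A compact family of discs.} Let $L$ be a Lipschitz constant of $h$ on
$\{|p|\le3\}$, and $K=2L+1$. Write $h\circ f_0=K\,O\,\beta$, where $\beta$ is a finite
Blaschke product and $O$ has no zero on $\bar\D$. Then $|O|\le1$ and
$\int_\T\log|O|\ge-C$.

Let $\cS$ be the set of marked discs equivalent to $f_0$ of the form $f=f_0+Os$, with
$s\colon\D\to\C^N$ holomorphic and $|s|\le1$. Its closure $\bar\cS$ under locally
uniform convergence is compact. Each $f\in\bar\cS$ satisfies $|f|\le3$ and
\begin{equation}\label{rouche}
h\circ f=K\,O\,(\beta+s'),\qquad |s'|\le\tfrac12 .
\end{equation}
So $h\circ f$ has exactly $\deg\beta$ zeros, all in a fixed compact subset of $\D$,
and it is bounded below near $\T$.

Put $Q(t)=\prod_j(t-t_j)^{m\ord_EI}$. For $f\in\bar\cS$, the vector $(\sigma\circ f)/Q$
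is holomorphic, and its value at $t_j$ lies on the line defined by $\tilde f_0(t_j)$.
If this vector has no zero, then $f\in\cS$. Any zero of it is a zero of $h\circ f$.
Choose a linear form $\ell$ such that $\ell(\sigma\circ f_0)/Q$ does not vanish at the
zeros of $h\circ f_0$. Choose $t_0$ with $|t_0|=\frac12$ and $h(f_0(t_0))\ne0$. Set
$$R(f)=h(f(t_0))\prod_{h(f(t))=0}\frac{\ell(\sigma\circ f)}{Q}(t),$$
counting zeros with multiplicity. This function is continuous on $\bar\cS$ and
holomorphic in holomorphic families. We have $R(f_0)\ne0$, and $R(f)\ne0$ implies
$f\in\cS$ and $f(t_0)\notin H$.

\step2 \emph{An extremal disc.} The functional
$$\cE(f)=-\int_\T\log(1-|s|^2)\in[0,\infty]$$
is convex in $s$, and lower semi-continuous in $L^2(\T)$ by Fatou's lemma. It is thus
weakly lower semi-continuous, hence lower semi-continuous on $\bar\cS$. Choose
$\delta>0$ with $\delta(\max\log|R|-\log|R(f_0)|)\le1$. As $P$ is bounded, the function
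$$P(f(t_0))-\cE(f)+\delta\log|R(f)|$$
attains its maximum on $\bar\cS\cap\{R\ne0\}$. From now on $f=f_0+Os\in\cS$ is a
maximum point. Comparison with $f_0$ gives $\cE(f)\le C$. We will show that
$|h(f(t_0))|\ge1/C$.

\step3 \emph{A frame along $f$.} Let $H^\infty$ be the ring of bounded holomorphic
functions on $\D$, and consider the $n\times k$ matrix $\mathsf M=du(V)\circ f$. A
power of $h$ lies in the ideal of the maximal minors of $du(V)$ on $X$. By
\eqref{rouche}, $h\circ f$ is a finite Blaschke product times a unit of $H^\infty$.
Hence the submodule $\mathsf M(H^\infty)^k$ of $(H^\infty)^n$ contains
$\beta'(H^\infty)^n$ for some finite Blaschke product $\beta'$.

Such a submodule equals $\Theta(H^\infty)^n$, with $\Theta$ a rational matrix which is
holomorphic on $\bar\D$ and unitary on $\T$. This follows by induction on the
colength. A maximal submodule containing it is given by a condition $w(t')\perp e$,
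with $t'\in\D$, and is the image of the matrix acting by the Blaschke factor of $t'$
on $e$ and by the identity on $e^\perp$.

Write $\Theta=\mathsf M\mathsf b$, with $\mathsf b$ a $k\times n$ matrix over $H^\infty$.
The columns $e_1,\dots,e_n$ of $(V\circ f)\mathsf b$ are tangent to $X$ along $f$, and
$du(e_j)$ is a unit vector on $\T$. A tangent vector $e$ satisfies
$|e|\le C|du(e)|/|\Delta|$, and $\Delta$ divides $h$. So \eqref{rouche} gives
\begin{equation}\label{norm}
|e_j|\le C/|O|\qquad\text{almost everywhere on }\T .
\end{equation}
Consider next
$$G=\omega\bigl((e_1\wedge\dots\wedge e_n)^{\otimes r}\bigr)
=(\det\Theta)^r\cdot(\omega/du^{\otimes r})\circ f .$$
At each point of $\D$, the order of $\det\Theta$ is the least order of a maximal minor
of $\mathsf M$. So the order of $G$ is the least order along $f$ of the regular
functions $\omega((V_{j_1}\wedge\dots\wedge V_{j_n})^{\otimes r})$. These have no common
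zero off $\Sigma$, so their ideal contains a fixed power of $I$. Thus $G$ is
holomorphic and vanishes only at the $t_j$, to order at most $C$. Since
$du^{\otimes r}/\omega$ is a regular function on $X$, we have
$\liminf_{|t|\to1}|G(t)|\ge1/C$. Divide $G$ by the Blaschke product of its zeros and
apply the minimum principle. As $|t_0-t_j|\ge\frac14$, we obtain
\begin{equation}\label{det}
|G(t_0)|\ge1/C .
\end{equation}

\step4 \emph{The second variation.} Let $O_1$ be the outer function with
$|O_1|=(1-|s|^2)|O|^2$ on $\T$. Then $|O_1|\le1$ and $\int_\T\log|O_1|\ge-C$, so Poisson's
formula gives $|O_1(t_0)|\ge1/C$. For small $\lambda\in\C^n$ put
$$f_\lambda=\Phi(f,O_1\mathsf b\lambda)=f_0+Os_\lambda .$$
On $\T$, the difference $s_\lambda-s$ is $1-|s|^2$ times a bounded function, which is
holomorphic in $\lambda$ and zero at $\lambda=0$. This bound may depend on $f$. Hence
$f_\lambda\in\cS$ for small $\lambda$, and $\cE(f_\lambda)$ is smooth in $\lambda$.

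At $\lambda=0$ we have $\partial s_\lambda/\partial\lambda_j=O_1e_j/O$. By \eqref{norm} its
norm on $\T$ is at most $C(1-|s|^2)$. The Levi form of $-\log(1-|s|^2)$ lies between $0$
and $(1-|s|^2)^{-2}$ times the Euclidean form. So the Levi form of $\cE(f_\lambda)$ at $0$
lies between $0$ and $C$ times the Euclidean form.

The map $\lambda\mapsto f_\lambda(t_0)$ pulls $|\omega|^{2/r}$ back to a volume form whose
density at $0$ is a fixed multiple of $|O_1(t_0)|^{2n}|G(t_0)|^{2/r}$. By \eqref{det}
this is at least $1/C$. In particular $\lambda$ is a local coordinate on $X$ at $f(t_0)$.
Apply Lemma~\ref{potential} to $q=\cE(f_\lambda)-\delta\log|R(f_\lambda)|$. The second
term is pluriharmonic, so we get $|h(f(t_0))|^{-2\tau}\le C$.
\end{proof}

\section{Collision of marked points}

We keep Notation~\ref{setup}. Contact vectors refer to the components $E_i$ of
$\mu^{-1}(H)$, and we put $A(\alpha)=\sum\alpha_ia(E_i)$.

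\begin{thm}\label{collision}
Let $f_\nu$ be a sequence of closed marked discs whose images shrink to $x$ and whose
marked points tend to $0$. Let $z_1,\dots,z_d$ be regular functions vanishing at $x$,
where $d\ge0$. Then there is an arc $\gamma\colon(\C,0)\to X$, not contained in $H$,
such that:
\begin{itemize}
\item[i)] $\gamma(0)\in\mu(E)\cap\{z_1=\dots=z_d=0\}$, and $\gamma(0)$ is as close to $x$
as we wish;
\item[ii)] $a(v_\gamma)\le lm\,a(E)+d$;
\item[iii)] $\ord(\phi\circ\gamma)\ge lm\ord_E\phi$ for every regular function $\phi$;
\item[iv)] the restriction of $\gamma$ to a small circle lies in the class of some $f_\nu$.
\end{itemize}
\end{thm}

We need a count of jets. Put $\Omega=du/\Delta$ and
$A_\Omega(\alpha)=\sum\alpha_i(1+\ord_{E_i}\Omega)$. Choose $\kappa\ge1$ such that
$h^\kappa\in I$ and $\ord_{E_i}du\le\kappa\ord_{E_i}h$ for all $i$, and let $M=2\kappa+4$.
For a contact vector $\alpha\ne0$, put $e=e(\alpha)=\sum\alpha_i\ord_{E_i}h$ and $L=Me$.

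Let $\gamma$ be a formal arc on $X$ with contact vector $\alpha$, and let
$\gamma'\equiv\gamma\bmod t^{L-e}$ be another arc on $X$. Coordinates on $Y$ are ratios of
generators of $I$, and $I$ has order at most $\kappa e$ along $\gamma$. Therefore
\begin{equation}\label{lifts}
\tilde\gamma'\equiv\tilde\gamma\bmod t^{L/2},
\end{equation}
and in particular $\gamma'$ also has contact vector $\alpha$.

\begin{lem}\label{jets}
Let $J(\alpha)$ be the set of $p\in(\C[t]/t^L)^N$ with $F(p)=0$, for which some formal arc
$\gamma$ on $X$ with contact vector $\alpha$ satisfies
$$p\equiv\gamma\bmod t^{L-e},\qquad u(p)\equiv u(\gamma)\bmod t^L .$$
Then $J(\alpha)$ is a finite union of irreducible constructible sets of dimension
$nL-A_\Omega(\alpha)$.
\end{lem}

\begin{proof}
The jets $\tilde\gamma$ modulo $t^L$ on $Y$ with contact vector $\alpha$ form a smooth
variety of pure dimension $nL-\sum\alpha_i$, possibly empty. Consider the variety of
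pairs $(\tilde\gamma,p)$ as in the statement. Let
$$\delta_1=\sum\alpha_i\ord_{E_i}\Delta\le e,\qquad
\delta_2=\sum\alpha_i\ord_{E_i}du\le L/2 .$$
We use that a square matrix over $\C[[t]]$ whose determinant has order $\delta\le L$ has,
modulo $t^L$, a kernel of dimension $\delta$, consisting of multiples of $t^{L-\delta}$.

Fix $\tilde\gamma$. Then $p=\gamma+(0,w)$ with $t^{L-e}\mid w$, and $F(p)=0$ is the linear
condition $(\partial F/\partial y)(\gamma)\,w=0$. So the variety of pairs is a vector bundle
of rank $\delta_1$ over the variety of jets.

Now fix $p$ and one $\tilde\gamma$ above it. By \eqref{lifts}, any other $\tilde\gamma'$
differs from $\tilde\gamma$, in local coordinates, by a multiple of $t^{L/2}$. The condition
$u(\gamma')\equiv u(\gamma)\bmod t^L$ is then linear in the difference, with a solution
space of dimension $\delta_2$. For each solution, the equations $F(\gamma)=F(\gamma')=0$
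show that $y(\gamma')-y(\gamma)$ is killed by $(\partial F/\partial y)(\gamma)$ modulo $t^L$.
Hence $\gamma'\equiv\gamma\equiv p\bmod t^{L-e}$. So every fiber over $J(\alpha)$ is an
affine space of dimension $\delta_2$. The claim follows, since
$\sum\alpha_i+\delta_2-\delta_1=A_\Omega(\alpha)$.
\end{proof}

\begin{proof} (of Theorem~\ref{collision})

\step1 \emph{A limit disc.} Replace the $f_\nu$ by the equivalent discs of
Proposition~\ref{enlarge}. A subsequence converges locally uniformly to a disc $f_\infty$
which is not contained in $H$. The marked values did not change, so $f_\infty(0)=x$.

Restrict to a smaller disc and rescale $t$. We may then assume that the convergence is
uniform near $\bar\D$, and that $h\circ f_\infty$ vanishes on $\bar\D$ only at $0$, to order
$d_0\ge1$. Replace $f_\nu$ by $\Phi(f_\nu,b_\nu)$, with general constants $b_\nu\to0$. By
Sard's theorem, away from its marked points $f_\nu$ now meets $H$ only at smooth points of
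$H$, transversally.

\step2 \emph{A finite-dimensional family.} Let $W$ be the affine algebraic set of pairs
$w=(q,p)$, where $q\in\C[t]$ is monic of degree $d_0$, $p\in\C[t]^N$ has degree less than
$Md_0$, and
$$F(p)\equiv0\bmod q^M,\qquad h(p)\equiv0\bmod q .$$
Each $f_\nu$ defines a point $w_\nu\in W$: take for $q$ the polynomial of zeros of
$h\circ f_\nu$, and for $p$ the remainder of $f_\nu$ modulo $q^M$. These points converge to
the point $w_\infty=(t^{d_0},p_\infty)$ defined by $f_\infty$.

Let $\cA$ be the Banach algebra of functions continuous on $\bar\D$ and holomorphic in $\D$.
Write $f_\infty=p_\infty+t^{Md_0}\varrho$. For $w=(q,p)$ near $w_\infty$, the map
$f^0=p+q^M\varrho$ is close to $f_\infty$ in $\cA^N$. Thus $h(f^0)$ is $q$ times a unit, and
$F(f^0)=q^M\epsilon$ with $\epsilon$ small. As $\Delta$ divides $h$, Cramer's rule gives a
matrix $\mathsf K$ over $\cA$, continuous in $w$, with
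$(\partial F/\partial y)(f^0)\,\mathsf K=q\cdot\mathrm{Id}$. For $\zeta\in\cA^{N-n}$,
$$F\bigl(f^0+(0,q^{M-1}\mathsf K\zeta)\bigr)
=q^M(\epsilon+\zeta+\text{terms of order at least two in }\zeta).$$
The contraction principle gives a small zero $\zeta$. We obtain a solution $f_w\in\cA^N$ of
$F=0$, continuous in $w$, with
$$f_{w_\infty}=f_\infty,\qquad f_w\equiv p\bmod q^{M-1},\qquad u(f_w)\equiv u(p)\bmod q^M .$$
Near $f_\infty(\T)$ the set $\{F=0\}$ equals $X$. So $f_w(\T)\subset X$, and hence
$f_w(\bar\D)\subset X$. The zeros of $h\circ f_w$ are those of $q$.

\step3 \emph{Dimension of the strata.} A \emph{type} is a list
$\mathbf t=(\alpha^1,\dots,\alpha^s)$ of non-zero contact vectors with
$\sum e(\alpha^j)=d_0$. There are finitely many types. Let $W_{\mathbf t}\subset W$ be the set
of pairs such that $q=\prod(t-c_j)^{e(\alpha^j)}$ with distinct $c_j$, and the jet of $p$ at
$c_j$ lies in $J(\alpha^j)$. By \eqref{lifts}, a point $w$ near $w_\infty$ lies in
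$W_{\mathbf t}$ if and only if $f_w$ has contact vector $\alpha^j$ at each $c_j$. Also, $w_\nu$
has the type of $f_\nu$. By Lemma~\ref{jets} and the Chinese remainder theorem,
$W_{\mathbf t}$ is a finite union of irreducible constructible sets of dimension
$$nMd_0-\sum_j\bigl(A_\Omega(\alpha^j)-1\bigr).$$
Write $\Omega^{\otimes r}=\chi\,\omega$. The rational function $\chi$ is invertible on
$X\setminus H$, and
\begin{equation}\label{AOmega}
A_\Omega(\alpha^j)=A(\alpha^j)+\tfrac1r\ord_{c_j}(\chi\circ f_w).
\end{equation}
The sum of the orders of $\chi\circ f_w$ is its winding number on $\T$, which does not depend
on $w$. So there is a constant $D$ such that, for every type occurring near $w_\infty$,
\begin{equation}\label{dim}
\dim W_{\mathbf t}=D-\sum_j\bigl(A(\alpha^j)-1\bigr).
\end{equation}

\step4 \emph{Specialization.} Record the marked points of $f_\nu$ along with $w_\nu$. After
passing to a subsequence, the resulting points of $\C^l\times W$ lie in one irreducible
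constructible set $\mathcal V^0$, whose points near $(0,w_\infty)$ are marked discs $f_w$
together with their marked points. A transversal intersection with $H$ outside $\Sigma$ has
$A=1$. So by \eqref{dim} we can choose $\mathcal V^0$ of dimension $D-l(m\,a(E)-1)$.

The closure $\mathcal V$ of $\mathcal V^0$ contains $(0,w_\infty)$. Let $\mathcal V'$ be an
irreducible component through this point of the subset of $\mathcal V$ given by
$$t_1=\dots=t_l,\qquad z_1(p(t_1))=\dots=z_d(p(t_1))=0 .$$
By Krull's theorem, $\dim\mathcal V'\ge\dim\mathcal V-(l-1)-d$. The $t_j$ are roots of $q$, so
$\mathcal V'\to W$ is finite. Any small neighborhood of $(0,w_\infty)$ in $\mathcal V'$ is
Zariski dense and is covered by finitely many types. Therefore it contains a point
$(t',\dots,t',w')$ whose type $\mathbf t=(\alpha^j)$ satisfies
$\dim W_{\mathbf t}\ge\dim\mathcal V'$. Number the roots so that $c_1=t'$. By \eqref{dim},
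\begin{equation}\label{total}
\sum_j\bigl(A(\alpha^j)-1\bigr)\le lm\,a(E)+d-1 .
\end{equation}

The set $\mathcal V^0$ is dense in $\mathcal V$ in the classical topology. So $f_{w'}$ is a
uniform limit of marked discs $f_w$ whose marked points all tend to $t'$. Let $j\ne1$. These
$f_w$ map a fixed neighborhood of $c_j$ into $\Reg(X)$, where the divisor of $\chi$ is $r$ times
a Cartier divisor. Comparing winding numbers, we see that $r$ divides
$\ord_{c_j}(\chi\circ f_{w'})$. By \eqref{AOmega}, $A(\alpha^j)$ is an integer. It is positive
because $X$ is klt. Hence the terms with $j\ne1$ in \eqref{total} are non-negative, and
$A(\alpha^1)\le lm\,a(E)+d$.

Let $\gamma$ be the germ of $f_{w'}$ at $t'$. We have just proved ii). Statement i) holds because
the marked values lie in the closed set $\mu(E)$, and iii) is Hurwitz's theorem. For iv), a small
loop of $\gamma$ is close to a loop of an approximating marked disc $f_w$ around all its marked
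points. That loop is homotopic in $\Reg(X)$ to $f_w|_\T$, which is close to $f_\infty|_\T$, hence
to $f_\nu|_\T$.
\end{proof}

\section{Lower semi-continuity and reciprocity}

We first remove the boundary. Let $(X,B)$ be log canonical and $g$ of order $o$. The quotient
$(\bar X,\bar B)$ has a projective crepant model $(\bar X_1,\bar B_1)$ which is $\Q$-factorial and
dlt, and whose exceptional divisors have coefficient one \cite[Theorem 10.4]{Fu}. Let
$\pi\colon X_1\to\bar X_1$ be its normalization in $\C(X)$, and let
$\Gamma=\sum(1-\frac1{e_D})D$ be the branch divisor of $\pi$, with $e_D$ the ramification index.
Then $\Gamma\le\bar B_1$ and $\lfloor\Gamma\rfloor=0$, so $(\bar X_1,\Gamma)$ is klt. Hence $X_1$
is klt. The crepant boundary $B_1=\pi^*(\bar B_1-\Gamma)$ is locally of the form
$\sum b_j\operatorname{div}(\phi_j)$, with $b_j>0$ and $\phi_j$ invariant regular functions.

Let $g$ act on $\A^2$, with coordinates $y_1,y_2$, by the scalar $e^{2\pi i/o}$. Put
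$$X^+=X_1\times\A^2,\qquad N=X^+/\langle g\rangle,\qquad\psi=y_1^o .$$
The map $X^+\to N$ is \'etale in codimension one. So $N$ is klt, and the map is \'etale over
$\Reg(N)$. Its monodromy along a loop is the winding number of $\psi$ modulo $o$. By
\eqref{quot}, the $g^{\pm1}$-twisted valuations on $X^+$ are the integral valuations $v$ on $N$ with
$v(\psi)\equiv\pm1\bmod o$. Their log discrepancy with respect to $B_1\times\A^2$ is
\begin{equation}\label{withB}
a(v)-\sum b_j\,v(\phi_j)\le a(v),
\end{equation}
where $a(v)$ is computed on $N$, without boundary.

\begin{proof} (of the Main Theorem, part (1))
We may assume that $(X,B)$ is log canonical. Let $v_0$ be a twisted valuation with center $\xi$,
and let $\xi_1$ be its center on $X_1$. The map $\bar\xi_1\to\bar\xi$ is proper and surjective. By
the theorem on the dimension of fibers, there is $\eta_1\in\bar\xi_1$ over $\eta$ with
$d:=\codim(\eta_1,\xi_1)\le\codim(\eta,\xi)$.

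Let $v=m\ord_E$ be the valuation on $N$ formed from $v_0$ and $\frac1o\ord_0$. Its center is
$\xi'=\xi_1\times0$, of codimension at least two. Put $\eta'=\eta_1\times0$. In view of
\eqref{withB} and the proof of Lemma~\ref{basic}.a), it suffices to find an integral valuation $w$
with center $\eta'$ such that
\begin{equation}\label{goal}
a(w)\le a(v)+d,\qquad w(\phi_j)\ge v(\phi_j),\qquad w(\psi)\equiv v(\psi)\bmod o .
\end{equation}

Shrink $N$ to an affine neighborhood of $\eta'$ on which a multiple of $K_N$ is trivial, and on which
$d$ functions $z_1,\dots,z_d$ cut out $\bar\eta'$ in $\bar\xi'$ as a set. Set up
Notation~\ref{setup} on $N$ with $l=1$. We take $h$ divisible by $\psi$ and by the $\phi_j$, and $Y$
such that $\mu^{-1}(\bar\eta')$ is a union of some of the $E_i$. For $x$ we take a general closed
point of $\bar\eta'$. Then every stratum of $\sum E_i$ contained in $\mu^{-1}(\bar\eta')$, whose
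image comes close enough to $x$, dominates $\bar\eta'$.

Choose points of $E$, lying on no other $E_i$, whose images tend to $x$. At each of them take local
coordinates in which $E$ is the first coordinate hyperplane, and the disc
$t\mapsto(\epsilon t^m,0,\dots,0)$ with $\epsilon$ small. The images of these discs satisfy the
hypotheses of Theorem~\ref{collision}. Let $\gamma$ be the resulting arc, and $w=v_\gamma$. By i) and
the choice of $x$, the center of $w$ is $\eta'$. The three conditions in \eqref{goal} are ii), iii)
and iv).
\end{proof}

\begin{proof} (of the Main Theorem, part (2))
By part (1) we may assume that $\eta$ is the generic point of $Z$. Both sides are then zero if
$g=\id$, so let $o\ge2$. By Lemma~\ref{basic}.b) we may assume that $(X,B)$ is klt and that $X^g$ is
the single closed point $\eta$. Put $n=\dim X+2=\dim N$. By Lemma~\ref{basic}.a), passing to
$X\times\A^2$ adds $\frac2o+2(1-\frac1o)=2$ to $a_g+a_{g^{-1}}$. Every $g^{\pm1}$-twisted valuation on
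$X\times\A^2$ is centered at the only fixed point. By \eqref{withB}, it therefore suffices to find
integral valuations $w_1,w_2$ on $N$ with
\begin{equation}\label{goal2}
w_1(\psi)\equiv1,\quad w_2(\psi)\equiv-1\bmod o,\qquad a(w_1)+a(w_2)\le n .
\end{equation}

\step1 \emph{An arc with monodromy $g$.} By Lemma~\ref{basic}.c) there is an integral valuation
$m_0\ord_{E_0}$ on $N$ whose value on $\psi$ is $1$ modulo $o$. Take the arc $(t^{m_0},t,0,\dots,0)$
at a general point of $E_0$ on a resolution, where the first coordinate defines $E_0$. Its image
$\gamma_0$ embeds a punctured disc in $\Reg(N)$, and $\ord(\psi\circ\gamma_0)\equiv1\bmod o$. Replace
$N$ by an affine neighborhood of $\gamma_0(0)$.

\step2 \emph{Marked discs in the symmetric square.} Let $S=\Sym^2N$. The map $N\times N\to S$ is
\'etale in codimension one, so $S$ is klt. Let $U$ be the Hilbert scheme of subschemes of length two of
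$\Reg(N)$. It is smooth, and $U\to S$ is birational onto its image, with one exceptional divisor $E$.
The blow-up of the diagonal of $N\times N$ has log discrepancy $n$ and is ramified of order two over
$E$. Hence $a(E)=\frac n2$.

Let $\psi_1,\psi_2$ be the pull-backs of $\psi$ to $N\times N$. Set up Notation~\ref{setup} on an affine
neighborhood in $S$ of the point $x=\{\gamma_0(0),\gamma_0(0)\}$, with $m=1$ and $l=2$. We take $h$
divisible by
\begin{equation}\label{three}
\psi_1+\psi_2,\qquad\psi_1\psi_2,\qquad(\psi_1-\psi_2)^2 .
\end{equation}

Let $\rho>0$ be small and $0<\epsilon\ll\rho$. For $|t|\le1$, the equation
$z^2-\rho tz+\epsilon^2=0$ defines a subscheme of length two of the punctured disc. Its image under
$\gamma_0$ is a point of $U$. This gives a disc in $U$ which meets $E$ exactly at
$t=\pm2\epsilon/\rho$, transversally. Its boundary lifts to $\Reg(N)\times\Reg(N)$ as
$(\gamma_0(z),\gamma_0(\epsilon^2/z))$, where $z$ turns once around $0$. So the two components of the
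lifted loop have monodromy $1$ and $-1$ modulo $o$.

Outside a closed subset of codimension two, $U\dashrightarrow Y$ is an open embedding whose image
meets $\mu^{-1}(\Sigma)$ only at points of $E$ lying on no other $E_i$. A closed disc in a manifold can
be moved off an analytic subset of codimension two by an arbitrarily small perturbation \cite{KZ}.
After such a perturbation we have a closed marked disc. Letting $\rho\to0$ and $\epsilon/\rho\to0$, we
obtain a sequence as in Theorem~\ref{collision}.

\step3 \emph{The limit.} Apply that theorem with $d=0$. We get an arc $\gamma$ such that $w=v_\gamma$
satisfies $a(w)\le2a(E)=n$. The map $N\times N\to S$ is \'etale over $\Reg(S)$, so iv) shows that
$\gamma$ lifts to an arc $(\gamma_1,\gamma_2)$ in $N\times N$. The orders of $\psi$ along $\gamma_1$ and
$\gamma_2$ are $1$ and $-1$ modulo $o$, in some order.

The valuation $w$ agrees with the order along $\gamma$ on the functions \eqref{three}. Let $\tilde w$
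be an extension of $w$ to $\C(N\times N)=\C(S)(\psi_1-\psi_2)$. Since $w((\psi_1-\psi_2)^2)$ is even,
$\tilde w$ is integral. The Newton polygon of the quadratic polynomial with roots $\psi_1,\psi_2$ shows
that
$$\{\tilde w(\psi_1),\tilde w(\psi_2)\}=\{\ord(\psi\circ\gamma_1),\ord(\psi\circ\gamma_2)\}.$$
Let $w_1,w_2$ be the restrictions of $\tilde w$ to the two factors, suitably ordered. They satisfy the
congruences in \eqref{goal2}. By Lemma~\ref{product},
$a(w_1)+a(w_2)\le a(\tilde w)=a(w)\le n$.
\end{proof}

\begin{rem}
Part (2) fails for log canonical singularities. Let $X$ be a cone over an elliptic curve, and let $g$ be
induced by a non-trivial torsion translation preserving the polarization. Then $g$ has no fixed point on
the blow-up of the vertex, so $a_g=+\infty$ there. Actions of this kind underlie the counterexample in
\cite{NS2}.
\end{rem}

\section{Large minimal log discrepancies}

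Let $X'\to X$ be a finite crepant Galois cover of log canonical log varieties, and let $g$ be an element of
its group. A $g$-twisted valuation restricts to an integral valuation on $X$. Hence, if $\eta'$ is a fixed
point of $g$ over $\eta$,
\begin{equation}\label{down}
a(\eta;B)\le a_g(\eta';B').
\end{equation}

\begin{proof} (of Corollary~\ref{half})
The non-Cartier locus of a $\Q$-Cartier Weil divisor is locally the branch locus of its index one cover. So
it suffices to treat a cover $X'\to X$, which we may assume Galois. Let $\zeta'$ be a point over the generic
point $\zeta$ of $Z$, and let $g\ne\id$ belong to its inertia group. The fixed locus of $g$ lies over the
branch locus, so $\zeta'$ is one of its generic points. Part (2) of the Main Theorem and \eqref{down} give
$2a(\zeta;B)\le\codim Z$. Now apply part (1), with the identity automorphism, to $\eta\in\bar\zeta$.
\end{proof}

\begin{proof} (of Theorem~\ref{index})
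Put $\beta=n-\frac{c+1}2$. We may assume $a(x)>\beta$. Let $X'\to X$ be the index one cover near $x$, let
$x'$ be the point over $x$, and let $\omega$ be a generator of $\mathcal O(K_{X'})$ which is an eigenvector of
the Galois group. For $j\in\Z/r$, let $g_j$ be the element with $g_j^*\omega=e^{2\pi ij/r}\omega$.

Write $\omega=\varphi\,\Omega$, with $\Omega$ a rational form on $X$. If $v$ is $g_j$-twisted, with restriction
$\lambda\ord_E$ to $X$, then $\lambda\in\Z$ and $a(v)=v(\varphi)+\lambda(1+\ord_E\Omega)$. The function
$\varphi$ has the same eigenvalue as $\omega$. Therefore
\begin{equation}\label{cong}
a_{g_j}(x')\equiv j/r\bmod\Z ,
\end{equation}
the left side being finite by Lemma~\ref{basic}.c).

Let $j$ be prime to $r$. The fixed locus of $g_j$ is the preimage of the set of points of index $r$. So the
Main Theorem gives
$$a_{g_j}(x')+a_{g_{-j}}(x')\le2n-c=2\beta+1 .$$
Both terms exceed $\beta$ by \eqref{down}, hence both lie in the open interval $(\beta,\beta+1)$. Choose $j$ so
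that $j/r$ is congruent to the least fraction with reduced denominator $r$ exceeding $\beta$. By \eqref{cong},
$a_{g_j}(x')$ is equal to this fraction, and we conclude by \eqref{down}.
\end{proof}

\begin{proof} (of Corollary~\ref{values})
In cases (1) and (2) we have $a(x)>n-2\ge0$, so $X$ is log canonical near $x$. It is even klt. Otherwise $x$
would lie in the closure of a point $\xi$ with $a(\xi)=0$ and $\codim\xi\ge2$, and part (1) of the Main Theorem
would give $a(x)\le n-2$. If $r=1$, then $a(x)$ is an integer not exceeding $n$, and (1) and (2) are clear. So
let $r>1$.

Let $c\ge2$ and $\beta$ be as above. Corollary~\ref{half}, applied to a component of the non-Cartier locus of
$K_X$, is not enough to bound $c$, but the displayed inequality in the last proof holds without any assumption
on $a(x)$. With \eqref{down} it gives $a(x)\le n-\frac c2$. Thus $c=3$ in case (1) and $c=2$ in case (2), while
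$c=n$ in case (3). In each case the hypothesis says that $a(x)>\beta$. Note that $a(x)\in\frac1r\Z$.

If $c$ is odd, then $\beta$ is an integer, and Theorem~\ref{index} gives $a(x)=\beta+\frac1r$.

Let $c$ be even, so that we are in case (2) or (3). Suppose that $r$ is even, and consider the involution
$g=g_{r/2}$. Its fixed locus has a component of codimension $c$ through $x'$, because the cover is \'etale in
codimension $c-1$. Hence $a_g(x')\le n-\frac c2$. By \eqref{cong} this improves to $a_g(x')\le\beta$,
contradicting \eqref{down}. So $r$ is odd. The least element of $\frac1r\Z$ exceeding $\beta$ is then
$\beta+\frac1{2r}$, and its reduced denominator is $r$. Theorem~\ref{index} gives $a(x)=\beta+\frac1{2r}$.

In each of the three ranges, the values obtained lie in the union of a finite set and a decreasing sequence, and
each value bounds $r$. This proves the last assertion.
\end{proof}

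\begin{exmp}
The bounds are attained. The product of $\A^{n-c}$ and the quotient $\frac12(1,\dots,1)$ of $\A^c$ gives equality
in Corollary~\ref{half}. For $r>1$, consider the products of $\A^{n-c}$ with the isolated quotients of $\A^c$ of
type
$$\tfrac1r(1,-1,\dots,1,-1,1)\quad(c\ge3\text{ odd}),\qquad
\tfrac1r(1,-1,\dots,1,-1,1,-2)\quad(c\text{ even},\ r\text{ odd}).$$
They have index $r$. Computing ages gives $a(x)=n-\frac{c+1}2+\frac1r$ for the first, and
$a(x)=n-\frac{c+1}2+\frac1{2r}$ for the second. So Theorem~\ref{index} is sharp in these cases, and all the values
listed in Corollary~\ref{values} for $r>1$ occur, provided $n\ge3$ in case (1).
\end{exmp}

\begin{rem}
Our results stop short of a full description of the range $a(x)>n-2$. We do not determine the values in
$(n-2,n-\frac32]$ when $K_X$ fails to be Cartier in codimension two. We also compute only the numbers, and not the
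singularities. In particular we do not prove that $a(x)=n-1$ characterizes compound Du Val points, as it does among
singular threefold points \cite{Am}.
\end{rem}

\end{document}
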